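\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\pc}{p_{\mathrm{c}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}

\title{Critical two-point function and susceptibility of long-range
self-avoiding walk beyond the mean-field regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study strictly self-avoiding walk on $\Zd$ with a step distribution
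$D(x)\asymp|x|^{-d-\alpha}$, with no small parameter. For every $d\ge1$ and
every $\alpha>d/2$, we prove that the sus\-cep\-ti\-bil\-i\-ty is
$O((\pc-p)^{-2\alpha/d})$. Hence the weighted number of $n$-step walks exceeds
its exponential growth by at most a power of $n$, in all dimensions and for
all $\alpha>0$. For $\alpha<d-1$, we also prove that the critical two-point
function is finite and that
$G_{\pc}(x)\le|x|^{-(d-1-\alpha)/(\alpha\vee1)+o(1)}$. This covers all
$\alpha<2$ in three dimensions and all $\alpha<3$ in four dimensions. Both
results reach into the range of $\alpha$ where the model is predicted to have
the exponents of the nearest-neighbor walk, for which the two statements are
long-standing open problems on $\mathbb{Z}^3$ and $\mathbb{Z}^4$. The proofs
use neither the lace expansion nor renormalization.
\end{abstract}

\section{Introduction}

Self-avoiding walk is expected to obey power laws at its critical point in
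every dimension. Two very weak forms of this prediction are that the number of
$n$-step walks is at most a power of $n$ times its exponential growth, and
that the critical two-point function is finite and tends to zero. Even these
have resisted proof in low dimensions. One reason is that the two-point
function of self-avoiding walk is a sum of weights, rather than a probability
or a correlation of bounded spins. It has no a priori bound and no known
positive-correlation inequality.

For long-range steps, Chen and Sakai \cite{CS15} found the exact asymptotics
of the critical two-point function. Their proof compares the model with random
walk through the lace expansion. It therefore needs the dimension to be above
the upper-critical one, and the steps to be sufficiently spread out. Below the
upper-critical dimension the comparison is expected to be false, and the known
results concern a weak repulsion with parameters close to the boundary of the
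mean-field regime.

The aim of this paper is to obtain power-law bounds where no comparison with
random walk is available. We prove the first of the two statements above for
every dimension and every power-law tail, however light. We prove the second
one, with a pointwise rate of decay, in a range that includes the whole
long-range, non-mean-field regime in three dimensions.

\subsection{The model and known results}

Let $D$ be a probability distribution on $\Zd\setminus\{o\}$, where $o$ is the
origin. A self-avoiding walk (SAW) is a sequence
$\omega=(\omega_0,\dots,\omega_{|\omega|})$ of distinct points of $\Zd$. Let
\begin{equation}
c_n(x)=\sum_{\substack{\omega:o\to x\\|\omega|=n}}\,
\prod_{j=1}^nD(\omega_j-\omega_{j-1}),\qquad c_n=\sum_{x\in\Zd}c_n(x),
\end{equation}
where the first sum is over SAWs. The two-point function and the
susceptibility at fugacity $p\ge0$ are
\begin{equation}
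G_p(x)=\sum_{n\ge0}c_n(x)p^n,\qquad\chi_p=\sum_{x\in\Zd}G_p(x).
\end{equation}
Since $D(y)^n\le c_n\le1$ for any $y$, and $c_{m+n}\le c_mc_n$, the limit
$\pc=\lim_nc_n^{-1/n}$ exists in $[1,\infty)$, and
\begin{equation}\label{eq:fekete}
c_n\pc^n\ge1\qquad[n\ge0].
\end{equation}
Thus $\chi_p<\infty$ if and only if $p<\pc$, and $\chi_p\ge\pc/(\pc-p)$. It is
conjectured that, up to possible logarithmic factors,
\begin{equation}
\chi_p\approx(\pc-p)^{-\gamma},\qquad G_{\pc}(x)\approx|x|^{2-\eta-d}
\end{equation}
for some critical exponents $\gamma$ and $\eta$.

For the nearest-neighbor walk in $d\ge5$, mean-field behavior was established
by Hara and Slade \cite{HS92}. For $d=2,3,4$, the known upper bounds on
$c_n\pc^n$ are stretched exponentials. Hammersley and Welsh \cite{HW62} proved
$\exp(O(\sqrt n))$, and Kesten \cite{K64} proved
$\exp(O(n^{2/(d+2)}\log n))$ for $d\ge3$; see \cite{H18,DGHM20} for
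improvements in two dimensions. To our knowledge, it is still open whether
$G_{\pc}(x)<\infty$ on $\Zd$ for $d=2,3,4$ (cf.\ \cite{MS93}). Sharp results
exist for weakly self-avoiding walk in $d=4$ \cite{BBS15}, and the diameter
exponent $3/4$ has recently been announced for the honeycomb lattice
\cite{O26}.

Now let $D(x)\asymp|x|^{-d-\alpha}$. The upper-critical dimension is then
$2(\alpha\wedge2)$. Above it, and for sufficiently spread-out $D$, it is known
that $\gamma=1$ \cite{HHS08} and, for $\alpha\ne2$ and under regularity
assumptions on $D$, that
\begin{equation}\label{eq:CS}
G_{\pc}(x)\sim C|x|^{\alpha\wedge2-d}
\end{equation}
\cite{CS15}; the case $\alpha=2$ is in \cite{CS19}. The recent approach of
\cite{DMPS26} avoids the lace expansion, but it also uses a small parameter.
For $d\le3$ and $\alpha=(d+\varepsilon)/2$ with $\varepsilon$ small, the
renormalization group gives, for a weakly self-avoiding walk,
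\begin{equation}\label{eq:slade}
\gamma=1+\frac{\varepsilon}{2d}+O(\varepsilon^2)
\end{equation}
\cite{S18}, and $G_{\pc}(x)\asymp|x|^{\alpha-d}$ \cite{LSW17}.

The general picture for $d\ge2$ is due to Fisher, Ma and Nickel \cite{FMN72}
and Sak \cite{Sak73}. Let $\eta_{\mathrm{SR}}$ be the exponent of the
nearest-neighbor walk. Sak predicts that $2-\eta=\alpha$ for
$\alpha<2-\eta_{\mathrm{SR}}$, and that all exponents take their
nearest-neighbor values for larger $\alpha$. In three dimensions, simulations
give $2-\eta_{\mathrm{SR}}\approx1.97$ \cite{C17,CD16}. The location of the
crossover is still debated \cite{LCD26}, but both accounts put $\alpha>2$ in
the short-range universality class.

For long-range percolation there is a non-perturbative theory. Hutchcroft
proved power-law bounds for all $\alpha<d$ \cite{H21,H22}, and pointwise
estimates of the two-point function for $\alpha<1$ \cite{H24}. These proofs
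use the monotonicity of percolation. In \cite{H25} he introduced a method,
based on differentiating in a cutoff on the edge lengths, which gives
mean-field behavior for $d>3\alpha$, and he indicated that it also applies to
SAW when the tail is heavy enough. For SAW this means $\alpha<d/2$. We know of
no power-law bound for SAW with a general $D$ and $\alpha>d/2$.

\subsection{Main results}

We write $|x|$ for the supremum norm. Our only hypothesis is the following.

\begin{assumption}\label{ass}
There are $\alpha>0$ and $c_D,C_D\in(0,\infty)$ such that
\begin{equation}\label{eq:D}
c_D|x|^{-d-\alpha}\le D(x)\le C_D|x|^{-d-\alpha}\qquad[x\ne o].
\end{equation}
\end{assumption}

No symmetry, smoothness or spreading is required. In particular, the
distribution $D(x)\propto(|x|\vee L)^{-d-\alpha}$ considered in \cite{CS15} is
allowed for every $L\ge1$; discarding its mass at $o$ only rescales $p$.

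\begin{theorem}\label{thm:chi}
Let $d\ge1$ and $\alpha>d/2$, and assume the lower bound in \eqref{eq:D}. Then
there is a $C<\infty$ such that, for all $p<\pc$ and $n\ge1$,
\begin{equation}\label{eq:main1}
\chi_p\le C(\pc-p)^{-2\alpha/d},\qquad
1\le c_n\pc^n\le\sum_{k=0}^nc_k\pc^k\le Cn^{2\alpha/d}.
\end{equation}
If $\alpha\le d/2$, the same holds with any exponent larger than $1$ in place
of $2\alpha/d$.
\end{theorem}

\begin{theorem}\label{thm:G}
Let $0<\alpha<d-1$, assume \eqref{eq:D}, and let
\begin{equation}\label{eq:b}
b=\frac{d-1-\alpha}{\alpha\vee1}>0.
\end{equation}
Then $G_{\pc}$ is finite. Moreover, for every $\delta>0$ there is a $C<\infty$
such that, for all $x\ne o$ and $n\ge1$,
\begin{equation}\label{eq:main2}
G_{\pc}(x)\le\frac{C}{|x|^{b-\delta}},\qquad
\sum_{k\ge n}c_k(x)\pc^k\le\frac{C}{n^{b-\delta}}.
\end{equation}
\end{theorem}

\begin{remark}
(a) Theorem~\ref{thm:chi} applies to the nearest-neighbor walk perturbed by
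long steps of arbitrarily small amplitude and arbitrarily fast polynomial
decay. As far as we know, it is the first polynomial bound for a strictly
self-avoiding walk on $\mathbb{Z}^2$, $\mathbb{Z}^3$ or $\mathbb{Z}^4$ that is
predicted to lie in the short-range class. Its proof uses only
\eqref{eq:Bm} below, so long steps along a single axis would be enough, with a
different exponent.

(b) The exponent $2\alpha/d$ equals the mean-field value $1$ on the line
$d=2\alpha$. At $\alpha=(d+\varepsilon)/2$ it is $1+\varepsilon/d$, which
deviates from $1$ by the same order as \eqref{eq:slade}. For $d=3$ and
$\alpha=2$ we get $\gamma\le4/3$, while the numerical short-range value is
$1.157$ \cite{C17}.

(c) For $d=3$, Theorem~\ref{thm:G} covers the non-mean-field range
$3/2<\alpha<2$, including the narrow window above $1.97$ that Sak assigns to
the short-range class. For $d=4$, it covers the short-range values
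$2<\alpha<3$. By \eqref{eq:fekete} and \eqref{eq:main2}, the probability
$c_n(x)/c_n$ that the $n$-step walk ends at $x$ is summable in $n$, uniformly
in $x$. For comparison, the bound of \cite{DGHM16} for the nearest-neighbor
walk and $x$ next to the origin is $n^{-1/4+\delta}$.

(d) Our results fall short of the conjectured picture in three ways. The
exponents are not expected to be sharp; in particular we do not extend
\eqref{eq:CS}. Theorem~\ref{thm:G} says nothing for $\alpha\ge d-1$, which in
two dimensions excludes the whole non-mean-field regime. Finally, the
exponents deteriorate as $\alpha\uparrow\infty$, so the nearest-neighbor
problems remain open.
\end{remark}

Theorem~\ref{thm:chi} starts from the fact that two walks of length $N$ can be
joined by all but about $N^2$ steps. Long steps therefore behave like those of
a random walk, whatever the walks look like. This gives a differential
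inequality in the tradition of \cite{BFF84}, and a first polynomial bound. To
reach the exponent $2\alpha/d$, we remove some long steps and put them back at
a different fugacity, in the spirit of the cutoff in \cite{H25}. The
comparison between fugacities comes from the log-convexity of $\chi_p$ in
$\log p$.

For Theorem~\ref{thm:G}, we take two walks with the same displacement, place
them so that they touch, and exchange their tails. This is a version for open
walks of the polygon joining of Madras \cite{M95}, developed further by
Hammond \cite{Ham18}. The number of available positions is the size of the
boundary of the difference set of the two walks. The key point is that the
same difference set also limits the total weight of the walks produced: a
family of walks with small difference sets must be light, since otherwise long
steps would chain its members into too many SAWs. This plays the role of the
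bound on the largest cluster in \cite{H22}. The two estimates combine
favorably when $\alpha<d-1$, with no knowledge of the actual shape of the
walks.

\subsection{Notation and the organization}

Let $\cS$ be the set of SAWs starting at $o$. For a walk $\omega$, let
$V(\omega)$ be its set of vertices and
$e(\omega)=\omega_{|\omega|}-\omega_0$ its displacement. Let $J(\omega)$ and
$\ell(\omega)$ be the maximum and the sum of the norms
$|\omega_j-\omega_{j-1}|$ of its steps. Notice that
\begin{equation}\label{eq:ell}
\ell(\omega)\ge|\omega|\vee|e(\omega)|\vee J(\omega).
\end{equation}
For two walks we define
\begin{equation}
\Delta(\omega,\omega')=\big|V(\omega)-V(\omega')\big|
\le(|\omega|+1)(|\omega'|+1).
\end{equation}
This is the number of $v\in\Zd$ for which $\omega$ meets $\omega'+v$. We write
$\omega\circ y\circ\omega'$ for the walk that follows $\omega$, takes the step
$y$, and then follows a translate of $\omega'$. A unit vector is one of the
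$2d$ vectors $\pm\mathbf{e}_i$. Constants $c,C\in(0,\infty)$ may change from
line to line. They depend on $D$, and on $\delta$ when it is present.

In Section~\ref{sec:prelim}, we estimate the effect of inserting one step and
deduce a first polynomial bound on $\chi_p$. We prove Theorem~\ref{thm:chi} in
Section~\ref{sec:chi}, and use it to prove Theorem~\ref{thm:G} in
Sections~\ref{sec:rec} and~\ref{sec:decay}.

\section{Preliminaries}\label{sec:prelim}

In this section and in Section~\ref{sec:chi}, we use the lower bound in
\eqref{eq:D} only through the following consequence. Let $\kappa=\alpha/d$,
and let $B_m$ consist of $m$ points of $\Zd\setminus\{o\}$ nearest to $o$.
These points have norm at most $2m^{1/d}$. Hence, with $c_*=2^{-d-\alpha}c_D$,
\begin{equation}\label{eq:Bm}
|B_m|=m,\qquad D(y)\ge c_*m^{-1-\kappa}\qquad[m\ge1,\ y\in B_m].
\end{equation}

\subsection{Joining two walks by one step}

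We need to vary the step weights. Let $K$ be a function on $\Zd$ with
$0\le K\le pD$ for some $p<\pc$, and define
\begin{equation}
w_K(\omega)=\prod_{j=1}^{|\omega|}K(\omega_j-\omega_{j-1}),\quad
\chi(K)=\sum_{\omega\in\cS}w_K(\omega),\quad
N(K)=\frac1{\chi(K)}\sum_{\omega\in\cS}(|\omega|+1)w_K(\omega).
\end{equation}
Both sums are finite, and $N(K)$ is the mean number of vertices.

\begin{lemma}\label{lem:join}
For every $m\ge1$,
\begin{equation}\label{eq:join}
\big(m-N(K)^2\big)\chi(K)^2\le\sum_{y\in B_m}\frac{\partial\chi(K)}
{\partial K(y)}\le m\,\chi(K)^2.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating in $K(y)$ marks a step equal to $y$ and removes its weight.
Therefore
\begin{equation}
\frac{\partial\chi(K)}{\partial K(y)}=\sum_{\omega,\omega'\in\cS}
w_K(\omega)w_K(\omega')\,\ind\{\omega\circ y\circ\omega'\in\cS\}.
\end{equation}
This series is dominated by the one for $\chi_p^2$, which justifies
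differentiating term by term. The upper bound is now clear. For given
$\omega,\omega'$, the indicator vanishes for
$\Delta(\omega,\omega')\le(|\omega|+1)(|\omega'|+1)$ values of $y$. This gives
the lower bound.
\end{proof}

\subsection{A first polynomial bound on $\chi_p$}

It is convenient to set
\begin{equation}
X(s)=\chi_{\pc e^{-s}}\qquad[s>0].
\end{equation}

\begin{proposition}\label{prop:first}
For any $d\ge1$ and $\alpha>0$, we have $X(s)\le Cs^{-1-2\kappa}$ for
$s\in(0,1]$.
\end{proposition}

\begin{proof}
Let $p=\pc e^{-s}\ge1/e$ and $N=N(pD)$, so that $-X'/X=N-1$. Since
$X\ge1+p$, we have $N-1\ge(X-1)/X\ge1/4$, hence $N\le5(N-1)$. Take
$m=\lceil2N^2\rceil\le3N^2$. By \eqref{eq:Bm} and Lemma~\ref{lem:join},
\begin{equation}
(N-1)X=\sum_{y\ne o}pD(y)\frac{\partial\chi}{\partial K(y)}(pD)
\ge pc_*m^{-1-\kappa}\,\frac m2X^2\ge cN^{-2\kappa}X^2.
\end{equation}
It follows that $X\le C(-X'/X)^{1+2\kappa}$. Equivalently, the derivative of
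the positive function $X^{-1/(1+2\kappa)}$ is bounded below by a positive
constant on $(0,1]$. Integrating over $(0,s)$ proves the proposition.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of the bound on the susceptibility}\label{sec:chi}

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
The lower bound in \eqref{eq:D} remains true when $\alpha$ is increased, so we
may assume that $2\kappa>1$. It suffices to prove that
\begin{equation}
H(s)\equiv s^{2\kappa}X(s)\quad\text{is bounded on }(0,1].
\end{equation}
Indeed, this gives the bound on $\chi_p$, and the rest of \eqref{eq:main1}
follows from \eqref{eq:fekete} and $\sum_{k\le n}c_k\pc^k\le eX(1/n)$.

Suppose that $H$ is unbounded, and fix $\Lambda\ge2$ such that
\begin{equation}\label{eq:Lambda}
\Lambda^{2\kappa-1}>20.
\end{equation}
Constants in this proof may depend on $\Lambda$. We reach a contradiction in
three steps.

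\medskip\noindent\emph{Choice of $s$.}
By Proposition~\ref{prop:first}, $H(s)\le C/s$. Hence, for each $\tau>0$, the
continuous function $H(s)(s/(s+\tau))^2$ tends to $0$ as $s\downarrow0$, and
it attains its maximum over $(0,1]$. From now on $s$ denotes a maximizer, and
$A=H(s)$. As $\tau\downarrow0$, we have $A\to\infty$, and therefore $s\to0$.
We take $\tau$ so small that $\Lambda s\le1$. The factor $(s/(s+\tau))^2$ is
increasing in $s$, and dividing $s$ by $4$ divides it by at most $16$. Thus
$H(\Lambda s)\le A$ and $H(s/4)\le16A$, that is,
\begin{equation}\label{eq:regular}
X(s)=As^{-2\kappa},\qquad X(\Lambda s)\le\Lambda^{-2\kappa}X(s),\qquad
X(s/4)\le4^{2\kappa+2}X(s).
\end{equation}

\medskip\noindent\emph{Removal of steps.}
Let
\begin{equation}\label{eq:tm}
t=\frac{\Lambda^{2\kappa}}{2\pc X(s)},\qquad
m=\big\lfloor(c_*/t)^{1/\kappa}\big\rfloor.
\end{equation}
For large $A$, we have $m\ge cA^{1/\kappa}s^{-2}$. By \eqref{eq:Bm},
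$t/m\le D(y)$ for all $y\in B_m$. For $u\in[0,t]$ and $\sigma>0$, we can
therefore define
\begin{equation}
K_{u,\sigma}=\pc e^{-\sigma}\Big(D-\frac um\ind_{B_m}\Big)\ge0,\qquad
F(u,\sigma)=\frac1{\chi(K_{u,\sigma})}.
\end{equation}
The function $F$ is nondecreasing in both variables, and
$F(0,\sigma)=1/X(\sigma)$. By Lemma~\ref{lem:join},
\begin{equation}\label{eq:dF}
\pc e^{-\sigma}\Big(1-\frac{N(K_{u,\sigma})^2}m\Big)\le
\frac{\partial F}{\partial u}(u,\sigma)\le\pc e^{-\sigma}.
\end{equation}
Moreover, $\chi(K_{u,\sigma})$ is a power series in $e^{-\sigma}$ with
nonnegative coefficients. Hence $\log F$ is concave in $\sigma$, with
derivative $N(K_{u,\sigma})-1$.

By \eqref{eq:regular}, \eqref{eq:tm} and the upper bound in \eqref{eq:dF},
\begin{equation}
F(u,s/4)\ge\frac{4^{-2\kappa-2}}{X(s)},\qquad
F(u,s/2)\le\frac1{X(s/2)}+\pc t\le\frac{1+\Lambda^{2\kappa}}{X(s)}.
\end{equation}
Concavity then gives, uniformly in $u\in[0,t]$,
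\begin{equation}
N(K_{u,s/2})\le1+\frac4s\log\frac{F(u,s/2)}{F(u,s/4)}\le\frac Cs.
\end{equation}
So $N(K_{u,s/2})^2/m\le CA^{-1/\kappa}$, which is at most $1/(12\Lambda)$ when
$A$ is large. Integrating the lower bound in \eqref{eq:dF}, we obtain
\begin{equation}\label{eq:Fhalf}
F(t,s/2)\ge\Big(1-\frac1{12\Lambda}\Big)\pc e^{-s/2}t.
\end{equation}

\medskip\noindent\emph{Restoring the steps at another fugacity.}
By \eqref{eq:regular} and \eqref{eq:tm},
$F(t,\Lambda s)\ge1/X(\Lambda s)\ge2\pc t$. This is at least twice the
right-hand side of \eqref{eq:Fhalf}. We have
$s=(1-\vartheta)\frac s2+\vartheta\Lambda s$ with $\vartheta=1/(2\Lambda-1)$,
and $2^\vartheta\ge1+1/(3\Lambda)$. By concavity of $\log F(t,\cdot)$,
\begin{equation}
F(t,s)\ge\Big(1+\frac1{3\Lambda}\Big)\Big(1-\frac1{12\Lambda}\Big)
\pc e^{-s/2}t\ge\Big(1+\frac1{5\Lambda}\Big)\pc e^{-s/2}t.
\end{equation}
Using the upper bound in \eqref{eq:dF} once more, and $e^{-s/2}\ge1/2$, we
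arrive at
\begin{equation}
\frac1{X(s)}=F(0,s)\ge F(t,s)-\pc e^{-s}t\ge\frac{\pc t}{10\Lambda}
=\frac{\Lambda^{2\kappa-1}}{20\,X(s)}.
\end{equation}
This contradicts \eqref{eq:Lambda}, and Theorem~\ref{thm:chi} follows.
\end{proof}

\subsection{A recursive bound on walks with fixed endpoints}\label{sec:rec}

From now on we assume both bounds in \eqref{eq:D} and work at $p=\pc$. We
write $w=w_{\pc D}$ and $w(\cT)=\sum_{\omega\in\cT}w(\omega)$ for
$\cT\subset\cS$. A walk that does not start at $o$ is said to belong to $\cT$
if its translate starting at $o$ does. By Theorem~\ref{thm:chi}, with
$\bar\gamma=2\vee(2\alpha/d)$,
\begin{equation}\label{eq:a}
a(n)\equiv w\big(\{\omega\in\cS:|\omega|\le n\}\big)\le Cn^{\bar\gamma}
\qquad[n\ge1].
\end{equation}
By \eqref{eq:D}, there is a $q\in(0,1]$ such that, for every unit vector $u$,
\begin{equation}\label{eq:q}
D(y+u)\ge qD(y)\qquad[y\ne o,\ y+u\ne o].
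\end{equation}
For $n\in\{1,2,4,8,\dots\}$, let
\begin{equation}
g(n)=\sup_{x\in\Zd}w\big(\{\omega\in\cS:e(\omega)=x,\
n\le\ell(\omega)<2n\}\big),
\end{equation}
and, for $n\ge2$, let $\bar g(n)=g(n/2)+g(n)+g(2n)+g(4n)$.

\begin{proposition}\label{prop:rec}
Let $\alpha<d-1$, and let $b$ be as in \eqref{eq:b}. For every $\delta>0$
there is a $C<\infty$ such that, for all $n\in\{2,4,8,\dots\}$,
\begin{equation}\label{eq:rec}
g(n)^2\le Cn^{-2b+\delta}+Cn^{-b+\delta}\,\bar g(n).
\end{equation}
\end{proposition}

The proof rests on two lemmas, which hold for all $d$ and $\alpha$. The first
one says that a random SAW with small difference sets is concentrated on a set
of small weight.

\begin{lemma}\label{lem:light}
For every $\delta>0$ there are $\eta_*\in(0,1)$ and $C<\infty$ such that the
following holds for all $n\ge1$, $\rho\ge1$ and $\theta\in(0,1)$. Let $\zeta$
be a random element of $\cS$ with $|\zeta|\le4n$ and $J(\zeta)\le2\rho$, and
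let $\tilde\zeta$ be an independent copy. If
\begin{equation}\label{eq:thin}
\PP\big(\Delta(\zeta,\tilde\zeta)>4\rho^d\big)\le\eta_*\theta^2,
\end{equation}
then there is a deterministic set $\cT\subset\cS$ with
\begin{equation}
w(\cT)\le C\theta^{-1}\rho^\alpha n^\delta,\qquad\PP(\zeta\in\cT)\ge1-\theta.
\end{equation}
\end{lemma}

The second one says that two disjoint walks seldom touch more than
logarithmically often. A \emph{contact} of walks $\zeta,\zeta'$ is a pair of
times $(s,t)$ such that $\zeta_s-\zeta'_t$ is a unit vector. Let
$I(\zeta,\zeta')$ be the number of contacts. Let $\cP_n$ be the set of pairs
of vertex-disjoint SAWs $(\zeta,\zeta')$, with at most $n$ steps each, such
that $\zeta$ starts at $o$; the walk $\zeta'$ may start anywhere.

\begin{lemma}\label{lem:contact}
For all $n,k\ge1$,
\begin{equation}
\sum_{(\zeta,\zeta')\in\cP_n}w(\zeta)w(\zeta')\,
\ind\{I(\zeta,\zeta')\ge k\}\le Cn^{2\bar\gamma+2}e^{-ck}.
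\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:rec}]
It suffices to prove \eqref{eq:rec} for large $n$ and for
$\delta\in(0,\frac12)$, with $(6b+5)\delta$ in place of $\delta$. Fix $x$, let
$\cW=\{\omega\in\cS:e(\omega)=x,\ n\le\ell(\omega)<2n\}$, and suppose that
$w(\cW)\ge n^{-b}$; otherwise there is nothing to prove for this $x$. All
constants below are independent of $x$ and $n$.

Every $\omega\in\cW$ has $1\le J(\omega)<2n$. Hence there is an
$r\in\{1,2,4,\dots,2n\}$ such that
$\cW_r=\{\omega\in\cW:r/2<J(\omega)\le r\}$ satisfies
\begin{equation}\label{eq:h}
h\equiv w(\cW_r)\ge\frac{w(\cW)}{2+\log_2n}\ge n^{-b-1}.
\end{equation}
Let $\mu$ be the probability measure $w/h$ on $\cW_r$. Walks in $\cW_r$ have
at most $2n$ vertices.

\medskip\noindent\emph{Step 1: a length scale $\rho$ for $\mu$.}
Take $\eta_*$ from Lemma~\ref{lem:light}, and define the constants
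\begin{equation}
j=\Big\lceil\frac{b+2}\delta\Big\rceil,\qquad\theta=\frac1{4(j+1)},\qquad
\eta_0=\frac12,\qquad\eta_{i+1}=\frac{\eta_*\theta^2\eta_i^2}4.
\end{equation}
Let $M_i$ be the least integer $M$ with $(\mu\otimes\mu)(\Delta>M)\le\eta_i$.
Then $1\le M_0\le M_1\le\dots\le4n^2\le n^3$. We can therefore fix an
$i<\lceil3/\delta\rceil$ such that $M_{i+1}\le n^\delta M_i$. Let
\begin{equation}
\rho=r\vee M_{i+1}^{1/d}.
\end{equation}
By the definition of the $M_i$,
\begin{equation}\label{eq:quantile}
(\mu\otimes\mu)(\Delta\ge M_i)>\eta_i,\qquad
(\mu\otimes\mu)(\Delta>\rho^d)\le\eta_{i+1}.
\end{equation}
Notice that $\eta_i$ is bounded below by a positive constant.

Call a random SAW $\zeta$ \emph{derived from $\mu$} if $J(\zeta)\le2\rho$ and
if $V(\zeta)$ is covered by a translate of $V(\omega^1)$ and a translate of
$V(\omega^2)$, where $\omega^1,\omega^2$ are random walks, possibly dependent,
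each of whose laws is at most $\mu/\eta_i$. Such a $\zeta$ has at most $4n$
steps. If $(\tilde\zeta,\tilde\omega^1,\tilde\omega^2)$ is an independent
copy, then
\begin{equation}
\Delta(\zeta,\tilde\zeta)\le\sum_{k,l\in\{1,2\}}
\Delta(\omega^k,\tilde\omega^l).
\end{equation}
By \eqref{eq:quantile}, the left-hand side exceeds $4\rho^d$ with probability
at most $4\eta_{i+1}/\eta_i^2=\eta_*\theta^2$. So Lemma~\ref{lem:light}
associates with every derived walk $\zeta$ a set $\cT$ such that
\begin{equation}\label{eq:container}
w(\cT)\le C\rho^\alpha n^\delta,\qquad\PP(\zeta\in\cT)\ge1-\theta.
\end{equation}

\medskip\noindent\emph{Step 2: the scale $\rho$ is large.}
We claim that
\begin{equation}\label{eq:rho}
\rho^{\alpha\vee1}\ge cn^{1-3\delta},\qquad\text{and hence}\qquad
\rho^{\alpha+1-d}\le Cn^{-b+3b\delta}.
\end{equation}
This is clear if $r\ge n/(2j)$, so we assume $r<n/(2j)$. For
$\omega\in\cW_r$ with steps $y_1,\dots,y_{|\omega|}$, let
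\begin{equation}
Z(\omega)=\sum_{T\subset\{1,\dots,|\omega|\}:|T|=j}\ \prod_{k\in T}|y_k|.
\end{equation}
Any $j$ steps have total norm less than $n/2$, while $\ell(\omega)\ge n$.
Choosing the elements of $T$ one after another, we see that
$Z(\omega)\ge(n/2)^j/j!$.

Sample $\omega$ from $\mu$, and then $T$ with probability
$\prod_{k\in T}|y_k|/Z(\omega)$. Deleting the steps in $T$ cuts $\omega$ into
walks $\zeta^0,\dots,\zeta^j$, each of which is derived from $\mu$. Let
$\cT_0,\dots,\cT_j$ be the associated sets. With probability at least $3/4$,
we have $\zeta^k\in\cT_k$ for all $k$. The pair $(\omega,T)$ is determined by
the pieces and the deleted steps. Therefore
\begin{equation}
\frac34\,h\,\frac{(n/2)^j}{j!}\le\prod_{k=0}^jw(\cT_k)\,
\bigg(\pc\sum_{0<|y|\le r}|y|D(y)\bigg)^j.
\end{equation}
By \eqref{eq:D} and $r\le\rho\wedge n$, the sum over $y$ is at most
$C\rho^{(\alpha\vee1)-\alpha}\log n$. With \eqref{eq:h} and
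\eqref{eq:container}, this gives
\begin{equation}
n^{j-b-1}\le C\big(\rho^{\alpha\vee1}n^{2\delta}\big)^{j+1}.
\end{equation}
Since $(b+2)/(j+1)\le\delta$, the claim \eqref{eq:rho} follows.

\medskip\noindent\emph{Step 3: the case $\rho=r$.}
Sample $\omega$ from $\mu$ and delete its first step of norm larger than
$r/2$. The two pieces are derived from $\mu$, and with probability at least
$1/2$ they both lie in their associated sets. Since $e(\omega)=x$, the deleted
step is determined by the two pieces. By \eqref{eq:D}, \eqref{eq:container}
and \eqref{eq:rho},
\begin{equation}\label{eq:case1}
h\le C\big(\rho^\alpha n^\delta\big)^2r^{-d-\alpha}
=C\rho^{\alpha-d}n^{2\delta}\le Cn^{-b+(3b+2)\delta}.
\end{equation}

\medskip\noindent\emph{Step 4: the case $\rho^d=M_{i+1}$.}
Let $\omega,\omega'\in\cW_r$ satisfy $\Delta(\omega,\omega')\ge M_i$, and let
$E=V(\omega)-V(\omega')$. Denote by $\partial E$ the set of $v\notin E$ that
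differ from a point of $E$ by a unit vector. The Loomis--Whitney inequality
\cite{LW49} states that $|E|^{d-1}$ is at most the product of the
cardinalities of the $d$ projections of $E$ on the coordinate hyperplanes.
Every coordinate line that meets $E$ also meets $\partial E$. Hence
\begin{equation}\label{eq:boundary}
|\partial E|\ge M_i^{(d-1)/d}\ge\rho^{d-1}n^{-\delta}.
\end{equation}

For $v\in\partial E$, the walks $\omega$ and $\omega'+v$ are disjoint and have
a contact. Let $(s,t)$ be the first contact in lexicographic order. We
exchange the tails after it, and define
\begin{equation}
\begin{aligned}
\zeta&=(\omega_0,\dots,\omega_s,\ \omega'_{t+1}+v,\dots,
\omega'_{|\omega'|}+v),\\
\zeta'&=(\omega'_0+v,\dots,\omega'_t+v,\ \omega_{s+1},\dots,
\omega_{|\omega|}),
\end{aligned}
\end{equation}
where a tail may be empty. The exchange alters at most two steps, each by a
unit vector. It has the following properties.
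\begin{itemize}
\item[(i)] We have $(\zeta,\zeta')\in\cP_{4n}$ and
$J(\zeta)\vee J(\zeta')\le r+1\le2\rho$. By \eqref{eq:q},
$w(\zeta)w(\zeta')\ge q^2w(\omega)w(\omega')$.
\item[(ii)] The walk $\zeta'$ starts at $v$. Each of $e(\zeta)-(x+v)$ and
$e(\zeta')-(x-v)$ is either zero or a unit vector.
\item[(iii)] We have $2n-2\le\ell(\zeta)+\ell(\zeta')\le4n$. So the larger of
$\ell(\zeta)$ and $\ell(\zeta')$ lies in $[n/2,8n)$.
\item[(iv)] The pair $(s,t)$ is a contact of $\zeta,\zeta'$, and exchanging
tails there gives back $\omega$ and $\omega'+v$. So at most $I(\zeta,\zeta')$
triples $(\omega,\omega',v)$ produce the same pair $(\zeta,\zeta')$.
\end{itemize}

Now sample $(\omega,\omega')$ from $\mu\otimes\mu$ conditioned on
$\Delta\ge M_i$, and then $v$ uniformly from $\partial E$. By
\eqref{eq:quantile} and (i), both $\zeta$ and $\zeta'$ are derived from $\mu$.
Let $\cT$ and $\cT'$ be the associated sets. Call a triple
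$(\omega,\omega',v)$ \emph{good} if $\zeta\in\cT$ and $\zeta'\in\cT'$. This
has probability at least $1/2$. By \eqref{eq:quantile} and
\eqref{eq:boundary},
\begin{equation}\label{eq:lower}
\sum_{(\omega,\omega',v)\text{ good}}w(\omega)w(\omega')\ge
\frac{\eta_i}2\,h^2\rho^{d-1}n^{-\delta}.
\end{equation}
Let $\mathcal Q\subset\cP_{4n}$ be the set of pairs produced by good triples.
By (i) and (iv), the left-hand side of \eqref{eq:lower} is at most
\begin{equation}\label{eq:upper}
q^{-2}\sum_{(\zeta,\zeta')\in\mathcal Q}w(\zeta)w(\zeta')\,I(\zeta,\zeta')
\le C\log n\sum_{(\zeta,\zeta')\in\mathcal Q}w(\zeta)w(\zeta')+n^{-2b-1}.
\end{equation}
Here we have used $I\le Cn$, and Lemma~\ref{lem:contact} with $k$ equal to a
large multiple of $\log n$.

To bound the last sum, consider first the pairs with
$\ell(\zeta')\ge\ell(\zeta)$. We choose $\zeta\in\cT$. By (ii), this leaves at
most $2d+1$ possibilities for the starting point $v$ of $\zeta'$, and then at
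most $2d+1$ possibilities for $e(\zeta')$. For each of these, the total weight
of the possible $\zeta'$ is at most $\bar g(n)$, by (iii). For the remaining
pairs, we first choose $\zeta'-v\in\cT'$ and argue in the same way. By
\eqref{eq:container},
\begin{equation}\label{eq:Q}
\sum_{(\zeta,\zeta')\in\mathcal Q}w(\zeta)w(\zeta')\le
(2d+1)^2\big(w(\cT)+w(\cT')\big)\bar g(n)\le C\rho^\alpha n^\delta\,\bar g(n).
\end{equation}
Combining \eqref{eq:lower}--\eqref{eq:Q} and then using \eqref{eq:rho}, we
obtain
\begin{equation}\label{eq:case2}
\begin{aligned}
h^2&\le C\rho^{\alpha+1-d}n^{2\delta}(\log n)\,\bar g(n)+Cn^{\delta-2b-1}\\
&\le Cn^{-b+(3b+2)\delta}(\log n)\,\bar g(n)+Cn^{-2b}.
\end{aligned}
\end{equation}

One of \eqref{eq:case1} and \eqref{eq:case2} always holds. Since
$w(\cW)\le Ch\log n$, in both cases
\begin{equation}
w(\cW)^2\le Cn^{-2b+(6b+5)\delta}+Cn^{-b+(6b+5)\delta}\,\bar g(n).
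\end{equation}
Taking the supremum over $x$ proves Proposition~\ref{prop:rec}, subject to the
two lemmas.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
Let $k=2\vee\lceil\bar\gamma/\delta\rceil$ and $\eta_*=1/(2k^2)$. Let $Q$ be
the law of $\zeta$. For a number $W>0$ to be chosen, set
\begin{equation}
\cT=\{\omega\in\cS:Q(\omega)>w(\omega)/W\},
\end{equation}
so that $w(\cT)\le W$. Suppose that $Q(\cT^{\mathrm c})>\theta$, and let $Q'$
be $Q$ conditioned on $\cT^{\mathrm c}$. By the definition of $\cT$ and by
\eqref{eq:thin},
\begin{equation}\label{eq:Qprime}
Q'(\omega)\le\frac{w(\omega)}{\theta W}\quad[\omega\in\cS],\qquad
(Q'\otimes Q')(\Delta>4\rho^d)\le\eta_*.
\end{equation}

Let $R=\lceil8k^2\rho\rceil$ and $Y=\{y\in\Zd:R<|y|\le2R\}$, so that
$|Y|\ge(2R)^d$. Sample independently $\zeta^1,\dots,\zeta^k$ from $Q'$ and
$y_1,\dots,y_{k-1}$ uniformly from $Y$, and form the walk
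\begin{equation}
\Gamma=\zeta^1\circ y_1\circ\zeta^2\circ\dots\circ y_{k-1}\circ\zeta^k.
\end{equation}
Fix $i<l$, and condition on everything except $y_i$. The $i$th and $l$th
pieces of $\Gamma$ meet for at most $\Delta(\zeta^i,\zeta^l)$ values of $y_i$.
Hence they meet with probability at most $\eta_*+4\rho^d/|Y|\le1/k^2$. There
are fewer than $k^2/2$ pairs, so $\PP(\Gamma\in\cS)\ge1/2$.

The steps $y_i$ are the only steps of $\Gamma$ with norm larger than $2\rho$.
Thus $\Gamma$ determines all the sampled variables. By \eqref{eq:D}, we have
$\pc|Y|\min_YD\ge c\rho^{-\alpha}$. Together with \eqref{eq:Qprime}, this
gives
\begin{equation}
\PP(\Gamma=\omega)\le\frac{(C\rho^\alpha)^{k-1}}{(\theta W)^k}\,w(\omega)
\qquad[\omega\in\cS].
\end{equation}
We sum over $\omega\in\cS$ with at most $k(4n+1)$ steps. By \eqref{eq:a} and
$\bar\gamma\le k\delta$,
\begin{equation}
(\theta W)^k\le2(C\rho^\alpha)^{k-1}a\big(k(4n+1)\big)\le
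\big(C_0\rho^\alpha n^\delta\big)^k,
\end{equation}
where $C_0$ depends only on $D$ and $\delta$. This is false for
$W=2C_0\theta^{-1}\rho^\alpha n^\delta$. For this choice of $W$, we must
therefore have $Q(\cT^{\mathrm c})\le\theta$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contact}]
Let $(\zeta,\zeta')\in\cP_n$. A contact shares one of its two times with fewer
than $4d-1$ other contacts. So we can select, by a fixed rule, a set
$\mathcal M$ of at least $I(\zeta,\zeta')/(4d)$ contacts, no two of which have
the same first time or the same second time.

For $S\subset\mathcal M$, let $\zeta^S$ be the walk obtained from $\zeta$ by
inserting the vertex $\zeta'_t$ right after $\zeta_s$, for every $(s,t)\in S$.
The inserted vertices are distinct and do not belong to $\zeta$. Hence
$\zeta^S\in\cS$ and $|\zeta^S|\le2n+1$. An insertion either replaces a step
$y$ by two steps $u$ and $y-u$, with $u$ a unit vector, or appends a step $u$
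at the end. By \eqref{eq:D} and \eqref{eq:q},
\begin{equation}
w(\zeta^S)\ge\lambda^{|S|}w(\zeta),\qquad\lambda\equiv\pc c_Dq>0.
\end{equation}

The inserted vertices are exactly the common vertices of $\zeta^S$ and
$\zeta'$. Therefore the map $(\zeta,\zeta',S)\mapsto(\zeta^S,\zeta')$ is
injective. If $S\ne\varnothing$, then $\zeta^S$ and $\zeta'$ intersect. Given
$\zeta^S$ and the steps of $\zeta'$, this leaves at most $2(n+1)^2$ possible
starting points for $\zeta'$. Summing over nonempty $S$, we obtain
\begin{equation}
\sum_{(\zeta,\zeta')\in\cP_n}w(\zeta)w(\zeta')
\Big((1+\lambda)^{I(\zeta,\zeta')/(4d)}-1\Big)\le2(n+1)^2\,a(2n+1)\,a(n).
\end{equation}
The lemma now follows from \eqref{eq:a}.
\end{proof}

\subsection{Derivation of the decay of $G_{\pc}$}\label{sec:decay}

\begin{proof}[Proof of Theorem~\ref{thm:G}]
It is enough to consider $\delta\in(0,b)$. Suppose that $g(n)=O(n^\beta)$ for
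some $\beta\ge-b$. Then also $\bar g(n)=O(n^\beta)$, and
Proposition~\ref{prop:rec}, applied with $\delta/2$, yields
\begin{equation}
g(n)=O(n^{\beta'}),\qquad\beta'=\frac{\beta-b+\delta/2}2\ge-b.
\end{equation}
By \eqref{eq:ell} and \eqref{eq:a}, we can start from $\beta=\bar\gamma$. The
iterates of the map $\beta\mapsto\beta'$ converge to $-b+\delta/2$. After
finitely many iterations, we therefore have $g(n)=O(n^{-b+\delta})$. Summing
over dyadic scales gives
\begin{equation}\label{eq:tail}
\sup_{x\in\Zd}w\big(\{\omega\in\cS:e(\omega)=x,\ \ell(\omega)\ge n\}\big)
\le Cn^{-b+\delta}\qquad[n\ge1].
\end{equation}
By \eqref{eq:ell}, every walk from $o$ to $x$ has $\ell(\omega)\ge|x|$, and
every walk with at least $n$ steps has $\ell(\omega)\ge n$. So both bounds in
\eqref{eq:main2} follow from \eqref{eq:tail}. Since $G_{\pc}(o)=1$, the
function $G_{\pc}$ is finite, and Theorem~\ref{thm:G} is proved.
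\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BBS15} Bauerschmidt, R., Brydges, D.~C. and Slade, G. (2015).
Logarithmic correction for the susceptibility of the 4-dimensional weakly
self-avoiding walk: a renormalisation group analysis.
\emph{Comm. Math. Phys.} \textbf{337} 817--877.

\bibitem{BFF84} Bovier, A., Felder, G. and Fr\"ohlich, J. (1984).
On the critical properties of the Edwards and the self-avoiding walk model of
polymer chains. \emph{Nuclear Phys. B} \textbf{230} 119--147.

\bibitem{CS15} Chen, L.-C. and Sakai, A. (2015).
Critical two-point functions for long-range statistical-mechanical models in
high dimensions. \emph{Ann. Probab.} \textbf{43} 639--681.

\bibitem{CS19} Chen, L.-C. and Sakai, A. (2019).
Critical two-point function for long-range models with power-law couplings:
the marginal case for $d\ge d_{\mathrm c}$.
\emph{Comm. Math. Phys.} \textbf{372} 543--572.

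\bibitem{C17} Clisby, N. (2017).
Scale-free Monte Carlo method for calculating the critical exponent $\gamma$
of self-avoiding walks. \emph{J. Phys. A} \textbf{50} 264003.

\bibitem{CD16} Clisby, N. and D\"unweg, B. (2016).
High-precision estimate of the hydrodynamic radius for self-avoiding walks.
\emph{Phys. Rev. E} \textbf{94} 052102.

\bibitem{DGHM20} Duminil-Copin, H., Ganguly, S., Hammond, A. and Manolescu, I.
(2020). Bounding the number of self-avoiding walks: Hammersley--Welsh with
polygon insertion. \emph{Ann. Probab.} \textbf{48} 1644--1692.

\bibitem{DGHM16} Duminil-Copin, H., Glazman, A., Hammond, A. and Manolescu, I.
(2016). On the probability that self-avoiding walk ends at a given point.
\emph{Ann. Probab.} \textbf{44} 955--983.

\bibitem{DMPS26} Duminil-Copin, H., Markar, A., Panis, R. and Slade, G.
(2026). A random walk approach to high-dimensional critical phenomena.
Preprint, arXiv:2605.21438.

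\bibitem{FMN72} Fisher, M.~E., Ma, S.-k. and Nickel, B.~G. (1972).
Critical exponents for long-range interactions.
\emph{Phys. Rev. Lett.} \textbf{29} 917--920.

\bibitem{HW62} Hammersley, J.~M. and Welsh, D.~J.~A. (1962).
Further results on the rate of convergence to the connective constant of the
hypercubical lattice. \emph{Quart. J. Math. Oxford} \textbf{13} 108--110.

\bibitem{Ham18} Hammond, A. (2018).
An upper bound on the number of self-avoiding polygons via joining.
\emph{Ann. Probab.} \textbf{46} 175--206.

\bibitem{HS92} Hara, T. and Slade, G. (1992).
Self-avoiding walk in five or more dimensions. I. The critical behaviour.
\emph{Comm. Math. Phys.} \textbf{147} 101--136.

\bibitem{HHS08} Heydenreich, M., van der Hofstad, R. and Sakai, A. (2008).
Mean-field behavior for long- and finite range Ising model, percolation and
self-avoiding walk. \emph{J. Stat. Phys.} \textbf{132} 1001--1049.

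\bibitem{H18} Hutchcroft, T. (2018).
The Hammersley--Welsh bound for self-avoiding walk revisited.
\emph{Electron. Commun. Probab.} \textbf{23} no.~5.

\bibitem{H21} Hutchcroft, T. (2021).
Power-law bounds for critical long-range percolation below the upper-critical
dimension. \emph{Probab. Theory Related Fields} \textbf{181} 533--570.

\bibitem{H22} Hutchcroft, T. (2022).
Sharp hierarchical upper bounds on the critical two-point function for
long-range percolation on $\Zd$. \emph{J. Math. Phys.} \textbf{63} 113301.

\bibitem{H24} Hutchcroft, T. (2024).
Pointwise two-point function estimates and a non-perturbative proof of
mean-field critical behaviour for long-range percolation. arXiv:2404.07276.

\bibitem{H25} Hutchcroft, T. (2025).
Critical long-range percolation I: High effective dimension.
Preprint, arXiv:2508.18807.

\bibitem{K64} Kesten, H. (1964).
On the number of self-avoiding walks. II.
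\emph{J. Math. Phys.} \textbf{5} 1128--1137.

\bibitem{LCD26} Li, Z., Chen, K. and Deng, Y. (2026).
The $4-\epsilon$ expansion for long-range interacting systems.
Preprint, arXiv:2602.07818.

\bibitem{LSW17} Lohmann, M., Slade, G. and Wallace, B.~C. (2017).
Critical two-point function for long-range $O(n)$ models below the upper
critical dimension. \emph{J. Stat. Phys.} \textbf{169} 1132--1161.

\bibitem{LW49} Loomis, L.~H. and Whitney, H. (1949).
An inequality related to the isoperimetric inequality.
\emph{Bull. Amer. Math. Soc.} \textbf{55} 961--962.

\bibitem{M95} Madras, N. (1995).
A rigorous bound on the critical exponent for the number of lattice trees,
animals, and polygons. \emph{J. Stat. Phys.} \textbf{78} 681--699.

\bibitem{MS93} Madras, N. and Slade, G. (1993).
\emph{The Self-Avoiding Walk}. Birkh\"auser, Boston.

\bibitem{O26} OpenAI (2026).
Mass and covering exponents for fixed-length honeycomb walks.
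Preprint, github.com/openai/math.

\bibitem{Sak73} Sak, J. (1973).
Recursion relations and fixed points for ferromagnets with long-range
interactions. \emph{Phys. Rev. B} \textbf{8} 281--285.

\bibitem{S18} Slade, G. (2018).
Critical exponents for long-range $O(n)$ models below the upper critical
dimension. \emph{Comm. Math. Phys.} \textbf{358} 343--436.

\end{thebibliography}
\end{document}
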